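# Rapid mixing and cutoff for interacting quantum spin systems with degenerate noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $n$ qubits which evolve under a finite-range Hamiltonian and a local noise with Hermitian jump operators. The noise may be very degenerate, for instance dephasing on a sparse set of sites, and the interaction may have any strength. Under a local bracket condition of Hörmander type, we prove by two separate methods that the relative entropy decays exponentially and that the semigroup is hypercontractive, with constants independent of $n$. The mixing time is therefore $O(\log n)$. For the dephased Ising and Heisenberg chains in a transverse field, this improves the $O(n^3)$ bound of Fang, Lu and Tong. Combining the two methods, we prove that all these systems exhibit cutoff on lattices of any dimension, with a window $O(\log\log n)$, in both the trace and the diamond distance.

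## 1 Introduction

This paper deals with the time a noisy quantum many-body system needs to forget its initial state. Common noises, such as dephasing, leave exponentially many states invariant. Relaxation then depends on the Hamiltonian, which moves the undamped observables towards the damped ones. We address two questions. Does this indirect mechanism mix the system in a time logarithmic in its size? Is the convergence abrupt, that is, does cutoff occur? We answer both positively under a local bracket condition, with no assumption of weak interaction, commutativity or translation invariance.

Our starting point is an idea used by Degond and Motsch [3] for the Persistent Turning Walker model. There, the noise acts on the curvature of a trajectory but not on its direction. The direction is controlled by writing the equation for a moment of the damped variable, in which the transport term produces the missing derivative, and by integrating this equation over a time window. We apply this idea around each site of a spin system. The damped moment becomes the commutator of the state with a jump operator, and the transport becomes the Hamiltonian flow.

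The first method implements the idea for the relative entropy. It bounds the sum of the single-site conditional entropies, integrated over a short time, by the entropy production. The second method works in $L^2$, where the same commutators are assembled into an exponential weight. It gives hypercontractivity, together with bounds at complex times. For cutoff, the first method reduces the problem to blocks of polylogarithmic size, and the second removes the entanglement between the blocks.

The closest earlier work on the first question is that of Fang, Lu and Tong [4]. They brought hypocoercivity to Lindblad equations and obtained mixing times $O(n^3)$ for the two chains mentioned above. Li and Lu [12] proved $L^2$ decay through a space-time Poincaré inequality. LaRacuente [11] proved delayed exponential decay of the entropy for each fixed finite-dimensional unital semigroup. See also [5, 22] for recent work on entropy decay and on the placement of the noise. Logarithmic mixing is known when every site is depolarized [1, 16], and in perturbative regimes such as high-temperature Gibbs sampling [18]. We know of no earlier size-independent result for degenerate noise and general interactions of arbitrary strength.

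On the second question, Kastoryano, Reeb and Wolf [9] proved quantum cutoff for product dynamics, and Vernier [20] studied it for quadratic fermions. To our knowledge, it was open for general interacting systems, even with depolarizing noise at every site. The classical model for our result is the theorem of Lubetzky and Sly [13] for the Ising model. We borrow from them the reduction to small blocks. Their proof of this reduction follows the random updates of the spins, and we replace it by an entropy argument. Combining a reversed Pinsker inequality with entropy decay is in the spirit of Salez [19].

Section 2 presents the model and the results. Sections 3 and 4 develop the two methods, and section 5 proves cutoff. Section 6 gives examples and section 7 concludes. The auxiliary lemmas are proved in appendices A, B and C.

## 2 The model: presentation and main results

Let $\Lambda$ be a metric space with $n$ points and closed balls $B(x,r)$. Each site $x$ carries a qubit with Pauli matrices $X_x,Y_x,Z_x$. The state evolves by $\rho_t=P_t\rho_0$, where $P_t=e^{t\mathcal L}$ and

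$$\mathcal L\rho=-i[H,\rho]-\sum_\alpha[V_\alpha,[V_\alpha,\rho]],\qquad H=\sum_{y\in\Lambda}h_y. \tag{2.1}$$

The operators $h_y$ and $V_\alpha$ are Hermitian. Every local Pauli noise has this form. We set

$$\mathcal T=i[H,\cdot\,],\qquad V_{\alpha,k}=\mathcal T^kV_\alpha,$$

and fix an integer $K\ge2$.

**Hypothesis 2.1 (locality).** *We have $|B(x,r)|\le K^{r+1}$. Each index $\alpha$ is assigned to a site $y(\alpha)$, with at most $K$ indices per site. The operator $h_y$ and the operators $V_\alpha$ assigned to $y$ are supported in $B(y,K)$ and have norm at most $K$.*

**Hypothesis 2.2 (bracket condition).** *For every $x$, each of $X_x,Y_x,Z_x$ is a noncommutative polynomial in the $V_{\alpha,k}$ with $k\le K$ and $y(\alpha)\in B(x,K)$. Its degree and the sum of the moduli of its coefficients are at most $K$.*

A system satisfying both hypotheses is called *$K$-admissible*. Hypothesis 2.1 allows any graph of bounded degree.

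Hypothesis 2.2 is the local and uniform version of a necessary condition. Indeed, suppose that the $V_{\alpha,k}$, $k\ge0$, do not generate the full matrix algebra. Their commutant is then nontrivial, stable under $\mathcal T$ and unaffected by the noise, so it never relaxes.

We allow $\rho_0$ to be entangled with an arbitrary finite-dimensional reference system, on which $\mathcal L$ does not act. For $B\subset\Lambda$, let

$$E_B\rho=2^{-|B|}\mathbf 1_B\otimes\mathrm{Tr}_B\,\rho=4^{-|B|}\sum_U U\rho U,$$

where $U$ runs over the Pauli strings on $B$. In particular, $\rho\le4^{|B|}E_B\rho$. With $D$ the relative entropy and $S$ the von Neumann entropy, we put

$$\mathrm{Ent}_B(\rho)=D(\rho\|E_B\rho)=S(E_B\rho)-S(\rho),\qquad \mathrm{Ent}(t)=\mathrm{Ent}_\Lambda(\rho_t)\le 2n.$$

Let $d(t)$ be the supremum of $\frac12\|\rho_t-E_\Lambda\rho_0\|_{\rm Tr}$ over initial states without a reference system. Let $d_\diamond(t)$ be the supremum when a reference system is allowed. Both are nonincreasing. We denote by $t_{\rm mix}(\varepsilon)\le t^\diamond_{\rm mix}(\varepsilon)$ the first times at which they are at most $\varepsilon$.

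Unless otherwise stated, constants are positive and depend only on $K$.

**Theorem 2.1.** *There are $C,\lambda$ such that, for every $K$-admissible system, every reference system and every initial state,*

$$\mathrm{Ent}(t)\le Ce^{-\lambda t}\,\mathrm{Ent}(0).$$

*Consequently, $t^\diamond_{\rm mix}(\varepsilon)\le C\log(n/\varepsilon)$ for $0<\varepsilon<1/2$.*

The order $\log n$ is attained by independent qubits. For the next result, there is no reference system, $\mathrm{tr}=2^{-n}\mathrm{Tr}$ and $\|f\|_p=(\mathrm{tr}|f|^p)^{1/p}$.

**Theorem 2.2.** *There is $\lambda$ such that every $K$-admissible system satisfies, for $t\ge1$,*

$$\|P_t\|_{2\to2e^{\lambda t}}\le1,\qquad \|P_t-E_\Lambda\|_{2\to2}\le e^{-\lambda t}.$$

Our main result applies to spaces of polynomial growth, such as tori and arbitrary finite subsets of $\mathbb Z^d$.

**Theorem 2.3.** *Consider $K$-admissible systems with $|B(x,r)|\le K(1+r)^K$, and let $0<\varepsilon<1/2$. There are $c,C,\kappa,n_0$, depending only on $K$ and $\varepsilon$, such that for $n\ge n_0$,*

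$$t^\diamond_{\rm mix}(\varepsilon)\le t_{\rm mix}(1-\varepsilon)+C\log\log n,\qquad t_{\rm mix}(1-\varepsilon)\ge c(\log n)^\kappa. \tag{2.2}$$

*Hence $t^\diamond_{\rm mix}(\varepsilon)/t_{\rm mix}(1-\varepsilon)\to1$ as $n\to\infty$. Cutoff holds in both distances, at the same time.*

## 3 Relaxation by the entropy method

### 3.1 Functional setting

The chain rule and the data processing inequality give

$$\mathrm{Ent}_{B\cup B'}(\rho)=\mathrm{Ent}_B(\rho)+\mathrm{Ent}_{B'}(E_B\rho)\le\mathrm{Ent}_B(\rho)+\mathrm{Ent}_{B'}(\rho). \tag{3.1}$$

For a matrix $\omega$ and $\sigma>0$, the Bogoliubov–Kubo–Mori form is

$$q(\omega|\sigma)=\int_0^\infty\mathrm{Tr}\big[\omega^*(\sigma+r)^{-1}\omega(\sigma+r)^{-1}\big]\,dr.$$

It is the square of a Hilbert norm in $\omega$. The next two lemmas are proved in appendix A. The first collects known facts, with (iv) taken from Gao and Rouzé [6].

**Lemma 3.1.**

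(i) *$q$ is jointly convex, and $q(\Phi\omega|\Phi\sigma)\le q(\omega|\sigma)$ for every unital channel $\Phi$.*

(ii) *If $\sigma\le M\sigma'$, then $q(\omega|\sigma')\le Mq(\omega|\sigma)$.*

(iii) *If $F,G$ commute with $\sigma$, then $q(F\omega G|\sigma)\le\|F\|_\infty^2\|G\|_\infty^2\,q(\omega|\sigma)$.*

(iv) *For states, $D(\rho\|\sigma)\le q(\rho-\sigma|\sigma)$. If $\rho\le M\sigma$, then $q(\rho-\sigma|\sigma)\le2M\,D(\rho\|\sigma)$.*

The second lemma allows us to change the state $\sigma$. Its point is the small factor in front of the error.

**Lemma 3.2.** *Let $\sigma,\sigma'>0$ be states, and let $\omega$ be Hermitian and traceless with $\pm\omega\le M\sigma$. For $0<s\le1/2$,*

$$q(\omega|\sigma)\le4s^{-1}q(\omega|\sigma')+16M^2s\,D(\sigma\|\sigma').$$

### 3.2 The time-integrated estimate

Let $b(t)=\sum_x\mathrm{Ent}_x(\rho_t)$.

**Proposition 3.3.** *There are $C_*,M\ge1$ such that, for $0<\tau\le1$,*

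$$\int_\tau^{2\tau}b(t)\,dt\le C_*\tau^{-M}\big(\mathrm{Ent}(0)-\mathrm{Ent}(2\tau)\big). \tag{3.2}$$

**Proof of Proposition 3.3:** By continuity we may assume $\rho_0>0$. Since $E_\Lambda\rho_t$ is constant, a computation in an eigenbasis of $\rho_t$ gives

$$-\frac d{dt}\mathrm{Ent}(t)=\sum_\alpha q([V_\alpha,\rho_t]\,|\,\rho_t)=:a(t). \tag{3.3}$$

*Step 1: local quantities.* Fix $x$ and let $B=B(x,r_0)$, with $r_0=10K^2$. Define

$$\|\omega\|_t^2=q(\omega|E_B\rho_t),\qquad e_x(t)=\mathrm{Ent}_B(\rho_t),\qquad b_{x,k}(t)=\sum_{y(\alpha)\in B(x,K)}\|[V_{\alpha,k},\rho_t]\|_t^2.$$

Let $a_x(t)$ be the part of the sum (3.3) with $y(\alpha)\in B$.

Operators supported in $B$ commute with $E_B\rho_t$. By Lemma 3.1 (iii), left and right multiplication by them is bounded for $\|\cdot\|_t$. Parts (ii) and (iv) give

$$\|\rho_t-E_B\rho_t\|_t^2\le Ce_x(t),\qquad \|[V_\alpha,\rho_t]\|_t^2\le Ca_x(t)\quad\text{if }y(\alpha)\in B. \tag{3.4}$$

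We also have $\sum_xa_x\le Ca$ and, by (3.1), $\sum_xe_x\le Cb$. We write $b_k=\sum_xb_{x,k}$.

*Step 2: the moment equation.* Fix $k<K$ and $\alpha$ with $y(\alpha)\in B(x,K)$. With $\mathrm{ad}\,F=[F,\cdot\,]$, set

$$\mathcal A=i\,\mathrm{ad}V_{\alpha,k},\qquad\mathcal A'=[\mathcal L,\mathcal A],\qquad\mathcal A''=[\mathcal L,\mathcal A'].$$

Terms with disjoint supports commute. Each of these three maps is therefore a sum of boundedly many products of maps $\mathrm{ad}\,F$, with $F$ bounded and supported in $B$. They annihilate $E_B\rho_t$, so (3.4) yields $\|\mathcal A''\rho_t\|_t^2\le Ce_x(t)$.

Moreover,

$$\mathcal A'=-i\,\mathrm{ad}V_{\alpha,k+1}-\sum_\beta\big((\mathrm{ad}V_\beta)^2\mathcal A-\mathcal A(\mathrm{ad}V_\beta)^2\big),$$

where only the $V_\beta$ overlapping $V_{\alpha,k}$ contribute. It follows that

$$\|[V_{\alpha,k+1},\rho_t]\|_t^2\le C\big(\|\mathcal A'\rho_t\|_t^2+b_{x,k}(t)+a_x(t)\big). \tag{3.5}$$

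The moment $\mathcal A\rho_t$ solves $(\partial_t-\mathcal L)\mathcal A\rho_t=-\mathcal A'\rho_t$. We integrate this equation over a window of length $s\le\min(t,1/2)$. More precisely, Taylor's formula for $r\mapsto P_r\mathcal A\rho_{t-r}$ reads

$$s\,\mathcal A'\rho_t=P_s\mathcal A\rho_{t-s}-\mathcal A\rho_t-\int_0^s(s-r)P_r\mathcal A''\rho_{t-r}\,dr. \tag{3.6}$$

For a function $\varphi$ of $r\in[0,s]$, define the average

$$\mathrm{Av}\,\varphi=\frac13\Big(\varphi(0)+\varphi(s)+\frac1s\int_0^s\varphi(r)\,dr\Big).$$

Then (3.6) says that $\mathcal A'\rho_t=\mathrm{Av}\,(P_r\omega_r)$, where

$$\omega_0=-\tfrac3s\mathcal A\rho_t,\qquad\omega_s=\tfrac3s\mathcal A\rho_{t-s},\qquad\omega_r=-3(s-r)\mathcal A''\rho_{t-r}\quad(0<r<s).$$

Introduce the state $\sigma'=\mathrm{Av}\,(P_rE_B\rho_{t-r})$. By Lemma 3.1 (ii) and (i),

$$q(\mathcal A'\rho_t|E_B\sigma')\le Cq(\mathcal A'\rho_t|\sigma')\le C\,\mathrm{Av}\big(s^{-2}b_{x,k}(t-r)+s^2e_x(t-r)\big).$$

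Since $\rho_t=P_r\rho_{t-r}$, data processing and convexity give

$$D(E_B\rho_t\|E_B\sigma')\le D(\rho_t\|\sigma')\le\mathrm{Av}\,e_x(t-r).$$

The matrix $\mathcal A'\rho_t$ is Hermitian and traceless. It satisfies $\pm\mathcal A'\rho_t\le CE_B\rho_t$, because for bounded $F,G$ supported in $B$,

$$\pm(F\rho G+G^*\rho F^*)\le F\rho F^*+G^*\rho G\le CE_B\rho.$$

We apply Lemma 3.2 with the states $E_B\rho_t$ and $E_B\sigma'$, insert the result in (3.5), and sum over $\alpha$ and $x$. We obtain

$$b_{k+1}(t)\le C\,\mathrm{Av}\big(s^{-3}b_k(t-r)+s\,b(t-r)\big)+Ca(t). \tag{3.7}$$

*Step 3: the bracket condition.* We have $\rho-E_x\rho=-\frac14\sum_U[U,\rho]U$, where $U$ runs over $X_x,Y_x,Z_x$. Hypothesis 2.2 and the Leibniz rule give

$$\|\rho_t-E_x\rho_t\|_t^2\le C\sum_{k\le K}b_{x,k}(t).$$

Note that $\pm(\rho_t-E_x\rho_t)\le3E_x\rho_t$ and $D(E_x\rho_t\|E_B\rho_t)\le e_x(t)$. For any $s'\in(0,1/2]$, Lemmas 3.1 (iv) and 3.2 then yield

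$$\mathrm{Ent}_x(\rho_t)\le q(\rho_t-E_x\rho_t|E_x\rho_t)\le \frac C{s'}\sum_{k\le K}b_{x,k}(t)+Cs'e_x(t).$$

We sum over $x$ and fix $s'$ small enough to absorb the last term. This proves

$$b(t)\le C\sum_{k\le K}b_k(t). \tag{3.8}$$

*Step 4: closing the estimate.* Put

$$\Delta=\mathrm{Ent}(0)-\mathrm{Ent}(2\tau),\qquad I(u)=\int_u^{2\tau}b,\qquad I_k(u)=\int_u^{2\tau}b_k.$$

By (3.3) and (3.4), $I_0(0)\le C\Delta$. Integrating (3.7) gives

$$I_{k+1}(u+s)\le C\big(s^{-3}I_k(u)+sI(u)+\Delta\big).$$

Given $0<\theta\le1/2$, we use this at step $k$ with $s=s_k=\theta^{4^{K-1-k}}$. Since $s_{k+1}^{-3}s_k=s_{k+1}$, induction shows that, for some $M=M(K)$ and all $k<K$,

$$I_{k+1}(u+(k+1)\theta)\le C\big(\theta^{-M}\Delta+s_kI(u)\big),$$

provided $u+K\theta\le2\tau$. We choose $\theta=u/K$ and use (3.8):

$$I(2u)\le C_1u^{-M}\Delta+C_1u\,I(u),\qquad0<u\le\tau.$$

Let $u_0=c\tau$, with $c\le1$ and $2^MC_1c\le1$. The number $J=\sup_{0<u\le u_0}u^MI(u)$ is finite, and the last inequality gives $J\le2^MC_1\Delta+J/2$. Therefore $I(\tau)\le I(u_0)\le C\tau^{-M}\Delta$. ∎

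**Proof of Theorem 2.1:** By (3.1), $\mathrm{Ent}(t)\le b(t)$, and $\mathrm{Ent}(t)$ is nonincreasing. With $\tau=1$, (3.2) gives

$$\mathrm{Ent}(2)\le \frac{C_*}{1+C_*}\,\mathrm{Ent}(0).$$

Iteration proves the exponential decay. The bound on the mixing time follows from Pinsker's inequality and $\mathrm{Ent}(0)\le2n$. ∎

## 4 Relaxation through an exponential weight in $L^2$

### 4.1 Local sums

In this section there is no reference system, and $\langle f,g\rangle=\mathrm{tr}(f^*g)$. The adjoint semigroup $P_t^*$ corresponds to the change $H\to-H$, so it is also $K$-admissible. We set

$$\mathcal W=\sum_x(1-E_x),\qquad w(f)=\langle f,\mathcal Wf\rangle.$$

We say that a linear map $\mathcal B$ is *attached* to $\Sigma\subset\Lambda$ if it acts only on the tensor factors in $\Sigma$ and $E_\Sigma\mathcal B=\mathcal BE_\Sigma=0$. For instance, $\mathrm{ad}\,F$ is attached to any set containing the support of $F$.

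A *local sum of size $g$* is a map $\sum_y\mathcal B_y$, where $\mathcal B_y$ is attached to $B(y,r_0)$ and $\|\mathcal B_y\|_{2\to2}\le g$. Both $\mathcal L$ and $\mathcal W$ are local sums of bounded size. The lemmas of this section are proved in appendix B.

**Lemma 4.1.** *If $\mathcal G$ and $\mathcal B$ are local sums of sizes $g$ and $g'$, then for all $j\ge0$,*

$$|\langle f,((\mathrm{ad}\,\mathcal G)^j\mathcal B)f\rangle|\le Cg'\,j!\,(Cg)^j\,w(f).$$

### 4.2 The smoothing estimate

**Proposition 4.2.** *There is $\tau_0\le1$ such that, for each $\tau\in(0,\tau_0]$, there is $\eta=\eta(K,\tau)>0$ with*

$$\|e^{\eta\mathcal W}e^{z\mathcal L}\|_{2\to2}\le1\qquad\text{for all }z\in\mathbb C,\ |z-\tau|\le\eta.$$

The proof uses a time-dependent quadratic form of the kind introduced by Hérau [7] and Villani [21]. We exponentiate it, as is done with escape functions in [8].

**Proof of Proposition 4.2:** The maps $\mathcal A_{\alpha,k}=\mathrm{ad}V_{\alpha,k}$ are self-adjoint and $\mathcal T$ is skew-adjoint. We have

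$$\mathcal L=-\mathcal T-\sum_\alpha\mathcal A_{\alpha,0}^2,\qquad[\mathcal T,\mathcal A_{\alpha,k}]=\mathcal A_{\alpha,k+1}.$$

Let $a_k(f)=\sum_\alpha\|\mathcal A_{\alpha,k}f\|_2^2$. Lemma 4.1 with $j=0$, and Hypothesis 2.2 with the Leibniz rule, give

$$a_{K+1}\le Cw,\qquad w\le C\sum_{k\le K}a_k. \tag{4.1}$$

Set $\nu=20K^2$. For $0<t\le1$ and $-1\le j\le2K+1$, put $g_j=t^{\nu-2(2K-j)^2}\le1$. Then

$$g_j\le t^2g_{j-1}\ \ (j\le2K),\qquad g_j=t^2\sqrt{g_{j-1}g_{j+1}}=t^8\sqrt{g_{j-2}g_{j+2}},\qquad g_{2K\pm1}=t^{\nu-2}, \tag{4.2}$$

whenever the indices are in range. Define

$$\mathcal G_t=\sum_\alpha\Big[\sum_{k=0}^Kg_{2k}\mathcal A_{\alpha,k}^2-\sum_{k=0}^{K-1}g_{2k+1}\big(\mathcal A_{\alpha,k}\mathcal A_{\alpha,k+1}+\mathcal A_{\alpha,k+1}\mathcal A_{\alpha,k}\big)\Big],\qquad\Gamma=\sum_{k=0}^Kg_{2k-1}a_k.$$

By (4.1) and (4.2),

$$t^{\nu-2}w\le C\Gamma,\qquad g_{2k-1}a_k\le C\Gamma\quad(0\le k\le K+1). \tag{4.3}$$

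We first compute the commutator with the transport. The Cauchy–Schwarz inequality gives

$$\langle f,[\mathcal T,\mathcal G_t]f\rangle\le-2\sum_{k<K}g_{2k+1}a_{k+1}+2\sum_{k\le K}g_{2k}\sqrt{a_ka_{k+1}}+2\sum_{k<K}g_{2k+1}\sqrt{a_ka_{k+2}}.$$

By (4.2) and (4.3), the last two sums are at most $Ct^2\Gamma$.

Next, $\dot g_j\le\nu g_j/t$. Since $g_{2k}\le t^2g_{2k-1}$, and $g_{2k+1}\le t^2\sqrt{g_{2k-1}g_{2k+1}}$ for $k<K$, we have $\langle f,\dot{\mathcal G}_tf\rangle\le Ct\Gamma$.

Finally, the commutator of $\mathcal G_t$ with the dissipative part of $\mathcal L$ is skew-adjoint. As $g_{-1}\le1$, we conclude that

$$\mathrm{Re}\langle f,(\mathcal L+[\mathcal G_t,\mathcal L]+\dot{\mathcal G}_t)f\rangle\le-(1-Ct)\,\Gamma(f). \tag{4.4}$$

Now let $z(t)=t+\zeta t^\nu$ with $\zeta\in\mathbb C$, $|\zeta|\le1$, and let $f_t=e^{\mathcal G_t}e^{z(t)\mathcal L}f$. Then $f_0=f$ and

$$\dot f_t=\sum_{j\ge0}\Big(\frac{\dot z}{j!}(\mathrm{ad}\,\mathcal G_t)^j\mathcal L+\frac1{(j+1)!}(\mathrm{ad}\,\mathcal G_t)^j\dot{\mathcal G}_t\Big)f_t.$$

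The maps $\mathcal G_t$ and $\dot{\mathcal G}_t$ are local sums of sizes $Cg_0$ and $Cg_0/t$. For small $t$, Lemma 4.1 bounds the contribution of all the terms not included in (4.4) by

$$C\big(g_0^2/t+|\dot z-1|\big)w\le Ct^{\nu-1}w\le Ct\,\Gamma.$$

Thus $\|f_t\|_2$ is nonincreasing on some interval $[0,\tau_0]$. This means that

$$\|e^{\mathcal G_\tau}e^{z\mathcal L}\|_{2\to2}\le1\qquad\text{for }|z-\tau|\le\tau^\nu.$$

It remains to compare the two weights. After decreasing $\tau_0$, (4.1) and (4.2) give

$$\langle f,\mathcal G_\tau f\rangle\ge\tfrac12\sum_{k\le K}g_{2k}a_k\ge c\tau^\nu w(f).$$

Let $\phi_s=e^{s\eta\mathcal W}e^{-s\mathcal G_\tau}f$ for $s\in[0,1]$. For small $\eta$, Lemma 4.1 yields

$$\tfrac12\tfrac d{ds}\|\phi_s\|_2^2=\mathrm{Re}\big\langle\phi_s,(\eta\mathcal W-e^{s\eta\mathcal W}\mathcal G_\tau e^{-s\eta\mathcal W})\phi_s\big\rangle\le(C\eta-c\tau^\nu)\,w(\phi_s).$$

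If $\eta$ is a small enough multiple of $\tau^\nu$, we obtain $\|e^{\eta\mathcal W}e^{-\mathcal G_\tau}\|_{2\to2}\le1$. The result follows. ∎

**Proof of Theorem 2.2:** Take $\tau=\tau_0$. On traceless operators $\mathcal W\ge1$, so $\|P_\tau-E_\Lambda\|_{2\to2}\le e^{-\eta}$. Iteration gives the second inequality.

For the first, we use the hypercontractivity of the product depolarizing channel on qubits [15, 10]: for every $n$, one has $\|e^{-\eta\mathcal W}\|_{2\to p_0}\le1$ with $p_0=1+e^{2\eta}$. Hence $\|P_\tau\|_{2\to p_0}\le1$.

Each $P_t$ is a unital channel, so it contracts every $\|\cdot\|_p$. Riesz–Thorin interpolation with $p=\infty$ gives $\|P_\tau\|_{p\to pp_0/2}\le1$ for all $p\ge2$. We iterate this bound $\lfloor t/\tau\rfloor\ge t/2$ times. ∎

### 4.3 Two consequences

A channel is *measure-and-prepare* if it has the form $\rho\mapsto\sum_j\mathrm{Tr}(F_j\rho)\,\pi_j$, where $F_j\ge0$, $\sum_jF_j=\mathbf 1$ and the $\pi_j$ are states.

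**Lemma 4.3.** *For a $K$-admissible system of $m$ qubits, $P_s$ is measure-and-prepare for all $s\ge C\log(m+1)$.*

The complex times in Proposition 4.2 prevent local observables from decaying too fast.

**Lemma 4.4.** *There are $C$ and $\kappa\le1$ such that $\|P_t^*Z_x\|_2\ge\exp(-Ct^{1/\kappa})$ for all $x$ and all $t\ge1$.*

## 5 Combination of the two methods: cutoff

We now work under the assumptions of Theorem 2.3. Constants may depend on $\varepsilon$, and $n$ is large. By Theorem 2.1, we can fix $T=C\log n$ with $T\ge t^\diamond_{\rm mix}(\varepsilon)+\log n$.

Given $R$, a *block family* is a collection of sets $B_i\subset\Lambda$ at mutual distances larger than $2R$. We write $A=\bigcup_iB_i$. The $R$-neighbourhoods $B_i^+$ of the blocks are disjoint.

We define a generator $\mathcal L_i$ on $B_i^+$ as follows. We keep the terms of (2.1) assigned to sites $y$ with $B(y,K)\subset B_i^+$. We add the jump operators $X_x,Y_x,Z_x$ at each $x\in B_i^+$ with $\mathrm{dist}(x,B_i)>R/2$. If $R\ge2r_0$, the brackets needed at the remaining sites are unchanged, so $\mathcal L_i$ is $(K+3)$-admissible. Let $\tilde P_t=\exp(t\sum_i\mathcal L_i)$.

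The following lemmas are proved in appendix C. The first is a Lieb–Robinson estimate (see [17]). The second uses the random shifts of Miller, Peng and Xu [14].

**Lemma 5.1.** *One can choose $R=C\log n$ so that, for every block family, every $t\le T$ and every state $\rho$ with a reference system,*

$$\|E_{A^c}(P_t-\tilde P_t)\rho\|_{\rm Tr}\le n^{-2}.$$

**Lemma 5.2.** *For $2/n\le\theta<1$, there is a random block family such that $\mathbb P(x\notin A)\le\theta$ for every $x$, and each block lies in a ball of radius $8R\theta^{-1}\log n$.*

**Proof of Theorem 2.3:** Let $t_0=t_{\rm mix}(1-\varepsilon)$. With $C_*$ and $M$ from Proposition 3.3, set

$$\tau=1/\log n,\qquad\theta=\tau^{M+1}/C_*.$$

Take the random family of Lemma 5.2. By polynomial growth, each $B_i^+$ has at most $m=(\log n)^C$ sites. By Lemma 4.3, there is a deterministic $s\le C\log\log n$ such that every $e^{s\mathcal L_i}$ is measure-and-prepare.

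*Step 1: the entropy of the blocks.* We claim that, for every realization of the family and every initial state with a reference system,

$$\mathrm{Ent}_A(E_{A^c}\rho_t)\le C_2m,\qquad t_0+s\le t\le T. \tag{5.1}$$

Consider first a product $\bigotimes_i\pi_i$ of states on the sets $B_i^+$. Let $\mu_i$ be the marginal on $B_i$ of $e^{(t-s)\mathcal L_i}\pi_i$. Put $\phi_i=2^{|B_i|}\mu_i$ and $\phi=\bigotimes_i\phi_i$.

Since $t-s\ge t_0$, Lemma 5.1 shows that $\frac12\mathrm{tr}|\phi-1|\le1-\varepsilon/2$, where tr is the normalized trace. Therefore

$$\prod_i\mathrm{tr}\sqrt{\phi_i}=\mathrm{tr}\sqrt\phi\ge\mathrm{tr}\min(\phi,1)\ge\varepsilon/2,$$

and so

$$\sum_i\mathrm{tr}(\sqrt{\phi_i}-1)^2=2\sum_i\big(1-\mathrm{tr}\sqrt{\phi_i}\big)\le2\log(2/\varepsilon).$$

For $0\le v\le2^m$ we have $v\log v-v+1\le Cm(\sqrt v-1)^2$. Hence

$$D\Big(\bigotimes_i\mu_i\,\Big\|\,2^{-|A|}\mathbf 1\Big)=\sum_i\mathrm{tr}(\phi_i\log\phi_i)\le Cm.$$

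Now let $\rho_0$ be arbitrary. By the choice of $s$, the state $\tilde P_s\rho_0$ is a mixture of states $(\bigotimes_i\pi_i)\otimes\rho'$, where $\rho'$ is a state of the remaining sites and the reference system. Since $\mathrm{Ent}_A$ is convex, we get $\mathrm{Ent}_A(E_{A^c}\tilde P_t\rho_0)\le Cm$.

To return to $P_t$, note that $\mathrm{Ent}_A$ is $|A|\log2$ minus the conditional entropy of $A$. By the Alicki–Fannes inequality [2], two states at trace-norm distance $\delta\le1$ have conditional entropies which differ by at most $4\delta|A|\log2+2h_2(\delta)$, where $h_2$ is the binary entropy. With Lemma 5.1, this proves (5.1).

*Step 2: from the blocks to the whole system.* By (3.1),

$$\mathrm{Ent}(t)\le\sum_{x\notin A}\mathrm{Ent}_x(\rho_t)+\mathrm{Ent}_A(E_{A^c}\rho_t).$$

Averaging over the random family gives $\mathrm{Ent}(t)\le\theta\,b(t)+C_2m$ for $t\in[t_0+s,T]$. We integrate this over $[t+\tau,t+2\tau]$ and apply Proposition 3.3 from time $t$. By the choice of $\theta$,

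$$\mathrm{Ent}(t+2\tau)-C_2m\le\mathrm{Ent}(t)-\mathrm{Ent}(t+2\tau).$$

Equivalently,

$$\mathrm{Ent}(t+2\tau)-C_2m\le\tfrac12\big(\mathrm{Ent}(t)-C_2m\big).$$

We iterate $\lceil\log_2(2n)\rceil$ times, which takes a time less than $4$. Since $\mathrm{Ent}\le2n$, we obtain

$$\mathrm{Ent}(t_0+s+4)\le C_2m+1.$$

By Theorem 2.1, the entropy falls below $2\varepsilon^2$ after a further time $C\log m$. Pinsker's inequality gives the first estimate in (2.2).

*Step 3: the lower bound.* Take $t=c(\log n)^\kappa$ with $c$ small, so that $t\le T$. By Lemma 4.4, $\|P_t^*Z_x\|_\infty\ge n^{-1/4}$ for all $x$.

Choose a maximal set of sites $x_1,\dots,x_N$ at mutual distances larger than $2R$. Then $N\ge n(\log n)^{-C}$. We use the singletons $\{x_i\}$ as blocks.

The Hermitian operator $\tilde P_t^*Z_{x_i}$ is supported in $B_i^+$. By Lemma 5.1, its norm is at least $n^{-1/4}/2$. We start each $B_i^+$ in an eigenstate realizing this norm, evolve by $\tilde P_t$, and measure the $Z_{x_i}$. The outcomes are independent. With suitable signs, their sum has mean at least $Nn^{-1/4}/2$ and variance at most $N$.

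In equilibrium, the same sum has mean $0$ and variance $N$. Since $Nn^{-1/4}/\sqrt N\to\infty$, Chebyshev's inequality and Lemma 5.1 give $d(t)\to1$. This proves the second estimate in (2.2). ∎

## 6 Examples

Each family below is $K$-admissible with $K$ independent of $n$. Theorems 2.1 and 2.2 apply to it, and so does Theorem 2.3 on any lattice.

**Depolarizing noise.** Suppose that fixed nonzero multiples of $X_x,Y_x,Z_x$ are jump operators at every site. Hypothesis 2.2 then holds for every bounded finite-range Hamiltonian. All such systems exhibit cutoff, at any fixed noise rate.

**Dephasing at every site.** Let $V_x=\sqrt{\gamma/2}\,Z_x$ with $\gamma>0$. For a basis configuration $\xi$, let $\xi^x$ be obtained by flipping the spin at $x$. Assume that $H$ satisfies Hypothesis 2.1 and that

$$|\langle\xi^x|H|\xi\rangle|\ge h_0>0\qquad\text{for all }\xi\text{ and }x.$$

Average $\mathcal TZ_x$ over the conjugations by products of the $Z_y$, with $y\in B(x,2K)\setminus\{x\}$. Only the matrix elements between $\xi$ and $\xi^x$ survive. The result is $X_xF$, where $F$ is local and diagonal, with entries of modulus at least $2h_0$.

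The inverse $F^{-1}$ is a polynomial in the neighbouring $Z_y$ with bounded coefficients. We thus recover $X_x$, and then $Y_x=iX_xZ_x$. Hypothesis 2.2 follows. This covers

$$H=\sum_{x\sim y}(J_1X_xX_y+J_2Y_xY_y+J_3Z_xZ_y)+h\sum_xX_x,\qquad h\ne0,$$

on every graph of bounded degree. The Ising and Heisenberg chains of [4] are particular cases.

**Sparse dephasing.** Fix $\ell\ge2$ and consider the Ising chain

$$H=\sum_x(JZ_xZ_{x+1}+hX_x+gZ_x),\qquad Jh\neq0,$$

with dephasing only at the multiples of $\ell$. On the infinite chain, let $\mathfrak A$ be the algebra generated by all the $V_{\alpha,k}$. It is stable under $\mathcal T$, and

$$\mathcal TZ_x=2hY_x,\qquad\mathcal TX_x=-2Y_x(JZ_{x-1}+JZ_{x+1}+g).$$

So if $Z_x\in\mathfrak A$, then $\mathfrak A$ also contains $X_x$, $Y_x$ and $Z_{x-1}+Z_{x+1}$. Since $Z_0\in\mathfrak A$, it suffices to show that $Z_1\in\mathfrak A$.

We know that $F=Z_{-1}+Z_1\in\mathfrak A$. Moving the right end of a Pauli string from $Z_j$ to $Z_{j+1}$ takes two commutators, one with $hX_j$ and one with $JZ_jZ_{j+1}$. Hence the only term of $\mathcal T^{2\ell-2}F$ acting on site $\ell$ is a nonzero multiple of $UZ_\ell$, where $U=X_1\cdots X_{\ell-1}$.

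Conjugation by $X_\ell\in\mathfrak A$ isolates this term, so $U\in\mathfrak A$. Then $2Z_1=F-UFU\in\mathfrak A$. By periodicity, finitely many polynomial identities suffice. They remain valid on every ring whose length is a large multiple of $\ell$.

## 7 Conclusion

The transfer of dissipation through a moment equation can be carried out site by site in an interacting quantum system, without losing any factor of the volume. Under a local bracket condition, it yields entropy decay, hypercontractivity and logarithmic mixing on graphs of bounded degree. On lattices it also yields cutoff.

The results are limited to Hermitian jump operators, for which the equilibrium is maximally mixed. We have not tracked the dependence of the constants on the noise rate. We also locate the cutoff time only between $c(\log n)^\kappa$ and $C\log n$. Its exact position, and the extension to Gibbs states at finite temperature, are not settled here.

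## Appendix A: proofs of section 3

**Proof of Lemma 3.1:** In an eigenbasis of $\sigma$, one checks that

$$q(\omega|\sigma)=\int_0^1\sup_O\Big\{2\,\mathrm{Re}\,\mathrm{Tr}(\omega^*O)-\mathrm{Tr}\big[\sigma\big(uOO^*+(1-u)O^*O\big)\big]\Big\}\,du.$$

This gives joint convexity and (ii). Monotonicity under $\Phi$ follows from the Kadison–Schwarz inequality for $\Phi^*$.

For (iii), the integrand in the definition of $q$ is the squared Hilbert–Schmidt norm of $(\sigma+r)^{-1/2}\omega(\sigma+r)^{-1/2}$, and $F,G$ commute with $(\sigma+r)^{-1/2}$.

For (iv), let $\sigma_u=(1-u)\sigma+u\rho$. Taylor's formula for $u\mapsto D(\sigma_u\|\sigma)$ gives

$$D(\rho\|\sigma)=\int_0^1(1-u)\,q(\rho-\sigma|\sigma_u)\,du.$$

We apply (ii), with $\sigma_u\ge(1-u)\sigma$ for the first bound and $\sigma_u\le M\sigma$ for the second. ∎

**Proof of Lemma 3.2:** By scaling $\omega$, we may take $M=1$. Then $\sigma\pm\omega$ are states bounded by $2\sigma$. Let $\mu=(1-s)\sigma+s\sigma'$. We have the identity

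$$\sum_\pm D(\sigma\pm\omega\|\mu)=\sum_\pm D(\sigma\pm\omega\|\sigma)+2D(\sigma\|\mu).$$

Together with Lemma 3.1 (iv) and the parallelogram law, it gives

$$q(\omega|\sigma)\le2\sum_\pm D(\sigma\pm\omega\|\sigma)\le2\sum_\pm D(\sigma\pm\omega\|\mu)\le4q(\omega|\mu)+4q(\sigma-\mu|\mu).$$

Since $\mu\ge s\sigma'$, we have $q(\omega|\mu)\le s^{-1}q(\omega|\sigma')$. Since $\sigma\le2\mu$, we have $q(\sigma-\mu|\mu)\le4D(\sigma\|\mu)$. By convexity, $D(\sigma\|\mu)\le sD(\sigma\|\sigma')$. ∎

## Appendix B: proofs of section 4

**Proof of Lemma 4.1:** If $\mathcal C$ is attached to $\Sigma$, then

$$|\langle f,\mathcal Cf\rangle|\le\|\mathcal C\|_{2\to2}\|(1-E_\Sigma)f\|_2^2\le\|\mathcal C\|_{2\to2}\sum_{x\in\Sigma}\|(1-E_x)f\|_2^2.$$

Expand $(\mathrm{ad}\,\mathcal G)^j\mathcal B$ into the terms $[\mathcal G_{y_j},\dots[\mathcal G_{y_1},\mathcal B_{y_0}]\dots]$. Such a term vanishes unless each ball $B(y_i,r_0)$ meets one of the previous balls. For a given $y_0$, there are thus at most $C^jj!$ nonzero terms.

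Each has norm at most $(2g)^jg'$ and is attached to $B(y_0,(2j+1)r_0)$. By Hypothesis 2.1, a given site belongs to at most $C^{j+1}$ of these last balls. Summing over $y_0$ gives the result. ∎

**Proof of Lemma 4.3:** Let $P_t'$ be the semigroup associated with the transposed operators $H^{\top}$ and $V_\alpha^{\top}$, so that $P_t'f=(P_t^*(f^\top))^\top$. It is $K$-admissible. So is $P_t\otimes P_t'$, on two copies of the system placed far apart.

On at most $2m$ qubits, $\|f\|_\infty\le2^{2m/p}\|f\|_p$. By Theorem 2.2 and duality, there is $u\le C\log(m+1)$ such that

$$\|P_u\|_{2\to\infty}\le2,\qquad\|P_u^*\|_{2\to\infty}\le2,\qquad\|P_u\otimes P_u'\|_{1\to2}\le2.$$

Let $\Omega=\sum_UU\otimes U^\top$, the sum being over Pauli strings. It is a positive multiple of the maximally entangled state, and $\|\Omega\|_1=1$. Since $(\mathrm{id}\otimes P_u')\Omega=(P_u\otimes\mathrm{id})\Omega$, the Hilbert–Schmidt norm of the map $P_{2u}$ on $L^2$ equals

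$$\|(P_{2u}\otimes\mathrm{id})\Omega\|_2=\|(P_u\otimes P_u')\Omega\|_2\le2.$$

By Theorem 2.2, for a large constant $v$, the map $P_{2u}(P_v-E_\Lambda)P_{2u}$ has trace-class norm at most $1/4$. We take its singular value decomposition on the real space of traceless Hermitian matrices, and compose with $P_u$ on both sides. This gives

$$P_{6u+v}=E_\Lambda+\sum_kp_k\,f_k\langle g_k,\cdot\,\rangle,\qquad p_k\ge0,\quad\sum_kp_k\le1,$$

where $f_k,g_k$ are traceless and Hermitian, with operator norm at most $1$. Now

$$E_\Lambda\rho+f_k\langle g_k,\rho\rangle=\sum_\pm\mathrm{Tr}\Big(\frac{1\pm g_k}2\,\rho\Big)\frac{1\pm f_k}{2^m}.$$

So $P_{6u+v}$ is a convex combination of measure-and-prepare channels. The property is preserved by composition with $P_t$. ∎

**Proof of Lemma 4.4:** Let $F(z)=e^{z\mathcal L^*}Z_x$. Since $\|\mathcal L^*Z_x\|_2\le C$, we can fix $\tau\le\tau_0$, depending only on $K$, with $\|F(\tau)\|_2\ge1/2$.

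By Proposition 4.2 and the semigroup property, $\|F(z)\|_2\le1$ when $t\ge\tau$ and $|z-t|\le\eta\lfloor t/\tau\rfloor$. This includes the disc $|z-t|\le\eta t/2$.

The function $\psi=-\log\|F\|_2$ is superharmonic and nonnegative on this disc, and it is nondecreasing on the positive real axis. Let $\beta\in(0,1)$ be the harmonic measure, seen from $0$, of the segment $[1/2,1]$ in the unit disc slit along that segment. The minimum principle gives

$$\psi(t)\ge\beta\,\psi\big((1+\eta/4)t\big),\qquad t\ge\tau.$$

Hence $\psi((1+\eta/4)^j\tau)\le\beta^{-j}\log2$ for all $j\ge0$. By monotonicity, $\psi$ grows at most polynomially, with constants depending only on $K$. ∎

## Appendix C: proofs of section 5

**Proof of Lemma 5.1:** Let $O$ act on $A$ and on the reference system, with $\|O\|_\infty\le1$. Put $O_t=P_t^*O$ and $c_x(t)=\|(1-E_x)O_t\|_\infty\le2$. By telescoping, $\|(1-E_\Sigma)O_t\|_\infty\le\sum_{y\in\Sigma}c_y(t)$. We have

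$$(\partial_t-\mathcal L^*)(1-E_x)O_t=[1-E_x,\mathcal L^*]\,O_t.$$

The commutator on the right is attached to $B(x,2K)$. Its norm is bounded independently of the reference system. Therefore, for $x\notin A$,

$$c_x(t)\le C\int_0^t\max_{y\in B(x,2K)}c_y(r)\,dr.$$

Iterating, we find $c_x(t)\le2(Ct)^j/j!$ when $\mathrm{dist}(x,A)>2Kj$. If $R$ is a large enough multiple of $\log n$, this gives $c_x(t)\le n^{-4}$ for $t\le T$ and $\mathrm{dist}(x,A)>R/2$.

The difference $\mathcal L^*-\sum_i\mathcal L_i^*$ consists of at most $Cn$ bounded terms. Each is attached to a set of bounded size at distance larger than $R/2$ from $A$. Duhamel's formula gives

$$\|(P_t^*-\tilde P_t^*)O\|_\infty\le CnT\,n^{-4}\le n^{-2}.$$

The lemma follows by duality. ∎

**Proof of Lemma 5.2:** Let $(\xi_y)_{y\in\Lambda}$ be independent exponential variables with mean $4R/\theta$. Define

$$B_y=\{x:\ \xi_y-\mathrm{dist}(x,y)>\xi_z-\mathrm{dist}(x,z)+2R\ \text{ for all }z\ne y\}.$$

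If $x\in B_y$ and $x'\in B_z$ with $y\neq z$, adding the two inequalities gives $\mathrm{dist}(x,x')>2R$. Taking $z=x$ shows that $B_y\subset B(y,\xi_y)$.

For all real $u$, we have $\mathbb P(\xi_y>u+2R)\ge e^{-\theta/2}\,\mathbb P(\xi_y>u)$. Conditioning on the other variables, $\mathbb P(x\in B_y)$ is at least $e^{-\theta/2}$ times the probability that $y$ maximizes $z\mapsto\xi_z-\mathrm{dist}(x,z)$. Summing over $y$, we find that $x$ is covered with probability at least $1-\theta/2$.

Finally, $\max_y\xi_y>8R\theta^{-1}\log n$ has probability at most $1/n\le\theta/2$. On this event we take the empty family. ∎
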